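\documentclass[11pt,a4paper]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\gR}{\mathrel{\mathcal R}}
\newcommand{\gL}{\mathrel{\mathcal L}}
\newcommand{\gH}{\mathrel{\mathcal H}}
\newcommand{\gJ}{\mathrel{\mathcal J}}
\newcommand{\leJ}{\leq_{\mathcal J}}
\newcommand{\geJ}{\geq_{\mathcal J}}
\newcommand{\Com}{\mathbf{Com}}
\newcommand{\bfW}{\mathbf{W}}
\newcommand{\DS}{\mathbf{DS}}
\newcommand{\Sp}{\mathbf{Sp}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\head}{\mathrm{head}}
\newcommand{\tail}{\mathrm{tail}}
\newcommand{\wt}{\widetilde}

\title{Classifying regular languages by their quantum communication complexity}
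\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper we extend the classification of Tesson and Th\'erien for the communication complexity of regular languages to quantum protocols. Two parties hold alternate letters of a word and have to decide membership with bounded error. We show that for every regular language the number of qubits needed is $O(1)$, $\Theta(\log\log n)$, $\Theta(\log n)$, $\wt\Theta(\sqrt n)$, or $\Theta(n)$, and we characterize each case in terms of the syntactic monoid. In particular, no language has complexity strictly between $\wt\Theta(\sqrt n)$ and $\Theta(n)$. The complexity is sublinear if and only if every Sch\"utzenberger group of the monoid is Abelian and embeds into a group given by explicit relations. All solution groups of binary linear systems arise from this construction. As a consequence, and in contrast to the classical classification and to the trichotomy for quantum queries, it is undecidable whether a regular language has sublinear quantum communication complexity.
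\end{abstract}

\section{Introduction}

A theorem of Tesson and Th\'erien describes how much two parties must communicate in order to decide membership in a regular language \cite{TT05}. Alice holds the $n$ odd-numbered letters of a word, Bob holds the $n$ even-numbered letters, and letters may be empty. The cost of the best randomized protocol is constant, $\Theta(\log\log n)$, $\Theta(\log n)$, or $\Theta(n)$. An effective condition on the syntactic monoid tells which case applies.

This theorem is part of a program which began in \cite{RTT98}. Deterministic, randomized, simultaneous and modular counting protocols are classified in \cite{TT05}, and nondeterministic protocols were studied by Ada \cite{Ada08}. To our knowledge the quantum case has remained open. It must behave differently. Disjointness and inner product are both described by regular languages, and both need a linear number of bits. However, disjointness needs only $\Theta(\sqrt n)$ qubits \cite{AA05,Raz03}, whereas inner product needs $\Theta(n)$ qubits \cite{CDNT98}.

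The closest quantum result concerns queries. Aaronson, Grier and Schaeffer proved a decidable trichotomy for the quantum query complexity of regular languages \cite{AGS19}. Its main part is an algorithm with $\wt O(\sqrt n)$ queries for star-free languages; Lee and Santha recently improved the dependence on the monoid \cite{LS26}. As usual, the tilde hides powers of $\log n$. By the simulation in \cite{BCW98}, star-free languages can therefore be decided with $\wt O(\sqrt n)$ qubits of communication. This does not tell us which languages with nontrivial groups are easy, nor whether other growth rates occur.

We answer both questions. There are exactly five complexity classes. The three smallest ones are the classical ones, and the classical linear class breaks into two parts, of complexity $\wt\Theta(\sqrt n)$ and $\Theta(n)$. Let us explain what separates them. Consider a homomorphism $\gamma$ from a submonoid $P\subseteq A^*$ to a finite Abelian group, and suppose the players are promised that their interleaved word $x\bowtie y$ belongs to $P$. We say that $\gamma$ \emph{splits} if under this promise we can write
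\[
\gamma(x\bowtie y)=f(x)\,g(y).
\]
In that case a constant number of bits suffices to compute $\gamma$. In every other case a linear number of qubits is needed. The local divisors of a finite monoid provide finitely many such homomorphisms. If all of them split, then quantum search can check the promises, and it evaluates the whole product with $\wt O(\sqrt n)$ qubits.

Splitting is more delicate than counting letters. Let $L_m$ consist of the words in $\{abc,cba\}^*$ where the number of blocks $cba$ is divisible by $m$. We will see that $L_m$ has linear complexity for $m\geq3$, but $L_2$ has complexity $\wt\Theta(\sqrt n)$, by a protocol which calculates in the quaternion group. In general, we associate with $\gamma$ a group $U(\gamma)$, and we prove that $\gamma$ splits if and only if its target group embeds into $U(\gamma)$.

Finally, we realize every solution group of a binary linear system as such a group $U(\gamma)$. Using a theorem of Slofstra \cite{Slo20}, we conclude that no algorithm decides whether quantum communication gives an asymptotic advantage for a given regular language.

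\section{Preliminaries}

Alphabets are finite, $\eps$ is the empty word, and $A_\eps=A\cup\{\eps\}$. For $x,y\in A_\eps^n$ we let $x\bowtie y=x_1y_1\cdots x_ny_n\in A^*$. Throughout, $M$ is a finite monoid. We also use $M$ as an alphabet, and $[w]\in M$ denotes the product of a word $w\in M^*$. Constants in asymptotic notation may depend on the monoid or the language.

We write $s\leJ t$ if $s\in MtM$. Green's relations $\gJ,\gR,\gL,\gH$ have their usual meaning, and $H_s$ is the $\mathcal H$-class of $s$. We need the following facts and their left-right duals, see \cite{Pin86}.
\begin{itemize}
\item[(G1)] If $sm\gJ s$, then $sm\gR s$.
\item[(G2)] If $h\gR s$ and $hr=s$, then $m\mapsto mr$ is a bijection from $H_h$ onto $H_s$.
\item[(G3)] If $sm\gR s$, then $s=se$ for some idempotent $e\leJ m$.
\end{itemize}
For (G3), choose $r$ with $smr=s$ and take the idempotent power of $mr$. A finite monoid is aperiodic if and only if its $\mathcal H$-classes are trivial. A regular language is star-free if and only if its syntactic monoid is aperiodic \cite{Sch65}.

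\medskip\noindent\textbf{Local divisors.}
For $s\in M$, the set $sM\cap Ms$ is a monoid with multiplication $ms\circ sm'=msm'$ and neutral element $s$. It is the \emph{local divisor} at $s$, see \cite{DK16}. The map $m\mapsto sm$ is a homomorphism from $\{m\mid sm\in Ms\}$ onto it. By (G2), its group of units is $H_s$; the group $(H_s,\circ)$ is the Sch\"utzenberger group of $s$. Hence
\[
P_s=\{w\in M^*\mid s[w]\gH s\}
\]
is a submonoid of $M^*$, and $\gamma_s(w)=s[w]$ defines a surjective homomorphism $\gamma_s:P_s\to H_s$.

\medskip\noindent\textbf{Protocols.}
Alice and Bob may share an entangled state which does not depend on their inputs. They apply local unitaries depending on their own inputs and send qubits to each other. At the end Alice measures her qubits, and the outcome must be correct with probability at least $2/3$. For $L\subseteq A^*$, let $Q_L(n)$ be the least number of qubits needed to decide whether $x\bowtie y\in L$, where Alice holds $x\in A_\eps^n$ and Bob holds $y\in A_\eps^n$. Similarly, $Q_M(n)$ is the number needed to compute $[x\bowtie y]$ for $x,y\in M_\eps^n$. Both functions are nondecreasing. We call the pair $x_iy_i$ a \emph{round}. We use three known results.
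\begin{itemize}
\item[(C1)] Deciding whether two subsets of $\{1,\dots,n\}$ are disjoint requires $\Omega(\sqrt n)$ qubits, even with entanglement \cite{Raz03}. Randomized protocols require $\Omega(n)$ bits \cite{KS92}.
\item[(C2)] Two integers with $k$ bits can be compared with bounded error using public coins and $O(\log k)$ bits \cite{Nis93}.
\item[(C3)] Grover search decides with bounded error and $O(\sqrt k)$ tests whether one of $k$ items is marked \cite{BBHT98}. If Bob holds a table with $n^{O(1)}$ entries of constant size, then Alice can make a quantum query to it with $O(\log n)$ qubits of communication \cite{BCW98}.
\end{itemize}
The next observation is the same as in the classical case \cite{TT05}.

\begin{lemma}\label{lem:synt}
Let $M$ be the syntactic monoid of a regular language $L$. Then $Q_L(n)\leq Q_M(n)$ and $Q_M(n)=O(Q_L(cn))$ for some constant $c$.
\end{lemma}
\begin{proof}
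For the first bound, apply the syntactic homomorphism to each letter. For the second, replace each element of $M$ by a fixed word representing it, while the other player inserts empty letters. The syntactic image of the resulting word $w$ is determined by a constant number of tests $uwv\in L$ with fixed words $u,v$. Each test is repeated a constant number of times to reduce the error.
\end{proof}

\subsection{Splitting homomorphisms}

Let $P$ be a submonoid of $A^*$ and let $\gamma:P\to G$ be a homomorphism to a finite Abelian group. We say that $\gamma$ \emph{splits} if for every $n$ there are maps $f,g:A_\eps^n\to G$ such that
\[
\gamma(x\bowtie y)=f(x)g(y)\qquad\text{whenever } x\bowtie y\in P.
\]
We consider the following classes of finite monoids $M$.
\begin{itemize}
\item $\Com$: the monoid $M$ is commutative.
\item $\bfW$: we have $euwve'=ewuve'$ for all $u,v,w\in M$ and all idempotents $e,e'\leJ w$.
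\item $\DS$: for every idempotent $e$, the set $\{m\mid m\geJ e\}$ is a submonoid.
\item $\Sp$: for every $s\in M$, the group $H_s$ is Abelian and $\gamma_s$ splits.
\end{itemize}
The condition for $\bfW$ is taken from \cite{TT05}. The condition for $\DS$ is one of the standard descriptions of this variety \cite{Alm94}. The class $\Sp$ is new; Section~\ref{sec:group} describes it by generators and relations. Our main result is the following classification.

\begin{theorem}\label{thm:main}
We have $\Com\subseteq\bfW\subseteq\DS\cap\Sp$. Let $L$ be a regular language with syntactic monoid $M$.
\begin{enumerate}
\item If $M\in\Com$, then $Q_L(n)=O(1)$.
\item If $M\in\bfW\setminus\Com$, then $Q_L(n)=\Theta(\log\log n)$.
\item If $M\in(\DS\cap\Sp)\setminus\bfW$, then $Q_L(n)=\Theta(\log n)$.
\item If $M\in\Sp\setminus\DS$, then $Q_L(n)=\Omega(\sqrt n)$ and $Q_L(n)=O(\sqrt n\,(\log n)^{4|M|+1})$.
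\item If $M\notin\Sp$, then $Q_L(n)=\Theta(n)$.
\end{enumerate}
The same bounds hold for $Q_M$, for every finite monoid $M$. The upper bounds need no entanglement, apart from public coins in the second case.
\end{theorem}

\begin{corollary}\label{cor:variety}
The class $\Sp$ is a variety of finite monoids, and it contains all aperiodic monoids.
\end{corollary}
\begin{proof}
By Theorem~\ref{thm:main}, $M\in\Sp$ if and only if $Q_M(n)=o(n)$. This property passes to finite direct products by running several protocols. It passes to divisors by lifting the letters. If $M$ is aperiodic, then all groups $H_s$ are trivial.
\end{proof}

We prove Theorem~\ref{thm:main} in Sections~\ref{sec:lower}--\ref{sec:small}.

\section{Lower bounds}\label{sec:lower}

In this section we establish the lower bounds of Theorem~\ref{thm:main}. We begin with a form of the factorization norm bound of Linial and Shraibman \cite{LS09}. By $\|Z\|$ we denote the operator norm.

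\begin{lemma}\label{lem:norm}
Consider a protocol with $q$ qubits and inputs in $X\times Y$. Assign to each output a complex number of modulus at most $1$, and let $\mu(x,y)$ be its expectation. Then every matrix $Z\in\mathbb C^{X\times Y}$ satisfies
\[
\Big|\sum_{x,y}Z(x,y)\mu(x,y)\Big|\leq 4^q\,\|Z\|\sqrt{|X||Y|}.
\]
\end{lemma}
\begin{proof}
Expand each transmitted qubit in the standard basis. The final state becomes $\sum_{t\in\{0,1\}^q}(A_t(x)\otimes B_t(y))\psi$, where $\psi$ is the initial state and all $A_t(x),B_t(y)$ have norm at most $1$. Alice's measurement and the assigned numbers define an operator $T$ of norm at most $1$. Thus,
\[
\mu(x,y)=\sum_{t,t'}\big\langle(1\otimes B_t(y)^*B_{t'}(y))\psi,\ (A_{t'}(x)^*TA_t(x)\otimes1)\psi\big\rangle=\langle v_y,u_x\rangle
\]
for vectors $u_x,v_y$ of norm at most $2^q$. The sum in the statement has modulus at most $\|Z\|(\sum_x\|u_x\|^2)^{1/2}(\sum_y\|v_y\|^2)^{1/2}$.
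\end{proof}

The next lemma is a direct product argument in the style of the discrepancy method. It applies to partial functions, which is essential for us.

\begin{lemma}\label{lem:sum}
Let $G$ be a finite Abelian group, let $E\subseteq X\times Y$ be finite, and let $c:E\to G$ be a map which is not of the form $c(x,y)=f(x)g(y)$. Then $\Omega(k)$ qubits are needed to compute $\prod_{i=1}^kc(x_i,y_i)$ under the promise that all $(x_i,y_i)$ belong to $E$.
\end{lemma}
\begin{proof}
View $E$ as a bipartite graph. We can choose $f,g$ such that $c=fg$ on a spanning forest. Some other edge violates this equation. It closes a simple cycle, with $\ell$ vertices on each side, along which the alternating product of the values of $c$ is not $1$. Choose a character $\chi$ of $G$ which is nontrivial on this product. Let $Z$ be the $\ell\times\ell$ matrix with entries $\chi(c(x,y))$ on the edges of the cycle and $0$ elsewhere.

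We claim $\|Z\|<2$. For unit vectors $u,v$, summing over the edges of the cycle gives
\[
\Big|\sum Z(x,y)u_xv_y\Big|\leq\sum|u_x||v_y|\leq\sum\frac{|u_x|^2+|v_y|^2}{2}=2.
\]
In the case of equality, all coordinates have the same nonzero modulus, and all $2\ell$ terms $Z(x,y)u_xv_y$ are equal. Then the alternating product of the entries of $Z$ along the cycle is $1$, a contradiction. The claim follows by compactness.

Given a protocol with $q$ qubits, assign to an output $h$ the number $\overline{\chi(h)}$. On each of the $(2\ell)^k$ inputs in the support of $Z^{\otimes k}$, the real part of $Z^{\otimes k}(x,y)\mu(x,y)$ is at least $2/3-1/3$. Lemma~\ref{lem:norm} yields $(2\ell)^k/3\leq4^q\|Z\|^k\ell^k$, hence $q=\Omega(k)$.
\end{proof}

\begin{lemma}\label{lem:nonsplit}
If $\gamma:P\to G$ does not split, then computing $\gamma(x\bowtie y)$ for $x,y\in A_\eps^n$ under the promise $x\bowtie y\in P$ requires $\Omega(n)$ qubits.
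\end{lemma}
\begin{proof}
Fix a length $n_0$ for which no maps $f,g$ exist. Apply Lemma~\ref{lem:sum} to $c(x,y)=\gamma(x\bowtie y)$, defined on the pairs of length $n_0$ with $x\bowtie y\in P$. Concatenating $\lfloor n/n_0\rfloor$ such pairs preserves the promise and multiplies their values.
\end{proof}

The reductions in the last three items below, and the commutator argument in the first, go back to \cite{RTT98,TT05}. The discrepancy bound for comparing numbers is also known \cite{BW16}.

\begin{proposition}\label{prop:lower}
Let $M$ be a finite monoid.
\begin{enumerate}
\item If $M\notin\Sp$, then $Q_M(n)=\Omega(n)$.
\item If $M\notin\DS$, then $Q_M(n)=\Omega(\sqrt n)$, and randomized protocols need $\Omega(n)$ bits.
\item If $M\in\DS\setminus\bfW$, then $Q_M(n)=\Omega(\log n)$.
\item If $M\notin\Com$, then $Q_M(n)=\Omega(\log\log n)$.
\end{enumerate}
\end{proposition}
\begin{proof}
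1. A protocol for $M$ computes $\gamma_s$ on $P_s$ if Alice puts $s$ in front of the input. If some $H_s$ is Abelian and $\gamma_s$ does not split, then Lemma~\ref{lem:nonsplit} applies. Otherwise some $H_s$ is not Abelian. Choose letters $a,b\in P_s$ whose images do not commute, and letters $a',b'\in P_s$ whose images are the respective inverses. In two rounds Alice plays $(a,a')$ or $(1,1)$, and Bob plays $(b,b')$ or $(1,1)$. The value of $\gamma_s$ is a nontrivial commutator for one of the four pairs, and it is neutral for the others. Apply Lemma~\ref{lem:sum} in the cyclic group generated by this commutator.

2. There are an idempotent $e=paq=p'bq'$ and factors $a,b$ such that $ab\not\geJ e$. We use three rounds for each element of a universe. Alice plays $(p,a,q)$ if the element is in her set, and $(1,1,1)$ otherwise. Bob does the same with $(p',b,q')$. If the sets are disjoint, then the total product is $1$ or $e$. If not, it has the factor $ab$, so it is neither $1$ nor $e$. Now use (C1).

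3. Choose idempotents $e,e'\leJ w$ with $euwve'\neq ewuve'$. Since $M\in\DS$, we have $ew\gJ e$ and $we'\gJ e'$. By (G1), there are $r,r'$ with $ewr=e$ and $r'we'=e'$. Suppose Alice holds $N$ bits and Bob holds an index $j\leq N$. In $O(N)$ rounds they form the word $eB_1\cdots B_Ne'$ with $B_i=b_ia_ib_i'a_i'b_i''$. Alice lets $(a_i,a_i')$ be $(w,1)$ or $(1,w)$ according to her $i$-th bit. Bob lets $(b_i,b_i',b_i'')$ be $(1,1,r)$ for $i<j$, $(1,u,v)$ for $i=j$, and $(r',1,1)$ for $i>j$. The product is $ewuve'$ or $euwve'$, so it reveals the $j$-th bit.

Let $N=2^k$, and let Alice's bits be the inner products modulo $2$ of her $k$-bit string with all $k$-bit strings. Then the players compute an inner product of length $k$. This costs $\Omega(k)$ qubits by Lemma~\ref{lem:sum}.

4. Let $ab\neq ba$. Alice places $a$ in round $i$, Bob places $b$ in round $j$, and all other letters are empty. The product tells whether $i\leq j$, that is, it gives the sign of $Z(i,j)=1/(j-i+\frac12)$. Hilbert's inequality states $\|Z\|\leq\pi$, and we have $\sum_{i,j\leq n}|Z(i,j)|=\Omega(n\log n)$. Lemma~\ref{lem:norm}, applied to the sign computed by the protocol, yields $4^q=\Omega(\log n)$.
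\end{proof}

\section{A quantum protocol for $\Sp$}\label{sec:upper}

In this section we show that $M\in\Sp$ implies $Q_M(n)=\wt O(\sqrt n)$. The induction over the $\mathcal J$-order and the search for a forbidden factor follow the aperiodic case in \cite{AGS19}. The additional step is to recover an element from its $\mathcal H$-class.

Let $M\in\Sp$ and fix inputs $x,y\in M^n$, where empty letters have been replaced by $1$. Write $x\bowtie y=z_1\cdots z_{2n}$. For an interval $I$ of positions, let $z_I\in M$ be the product of its letters. We obtain $x^I$ and $y^I$ by replacing all letters outside $I$ by $\eps$. For each $s\in M$, fix maps $f_s,g_s$ which split $\gamma_s$ on inputs of length $n+1$. Bob's \emph{table} consists of his letters and of the values $g_s(y^I,\eps)$ for all $s$ and $I$. It has $O(n^2)$ entries.

\begin{lemma}\label{lem:lookup}
Let $I$ be the concatenation of intervals $I'$ and $I''$. Suppose Alice knows these intervals, the element $s=z_{I'}$, and an element $t$, and suppose $s\gR z_I\gL t$. Then she can compute $z_I$ from one entry of Bob's table.
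\end{lemma}
\begin{proof}
The elements $s$ and $t$ determine the $\mathcal H$-class of $z_I$. Alice picks $h$ in this class and $r$ with $hr=s$. By (G2), we have $sz_{I''}r=z_Ir\in H_s$. Hence the word $(x^{I''},r)\bowtie(y^{I''},\eps)$ belongs to $P_s$, and
\[
z_Ir=f_s(x^{I''},r)\circ g_s(y^{I''},\eps).
\]
Since right multiplication by $r$ is injective on $H_h$, this determines $z_I$.
\end{proof}

\begin{proposition}\label{prop:upper}
If $M\in\Sp$ has $j$ different $\mathcal J$-classes, then $Q_M(n)=O(\sqrt n\,(\log n)^{4j+1})$.
\end{proposition}
\begin{proof}
Let $F\subseteq M$ be closed under factors, that is, $m\geJ m'\in F$ implies $m\in F$. For a nonempty interval $I$, let $\val_F(I)=z_I$ if $z_I\in F$, and $\val_F(I)=\bot$ otherwise. Put $\lambda=\log n$. We prove the following claim by induction on the number $i$ of $\mathcal J$-classes in $F$.
\begin{quote}
Alice can compute $\val_F(I)$ with bounded error using $O(\sqrt{|I|}\,\lambda^{4i})$ quantum queries to Bob's table.
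\end{quote}
The case $F=M$ and (C3) then give the proposition.

For $F=\emptyset$ there is nothing to compute. Otherwise $1\in F$. Let $J$ be a minimal $\mathcal J$-class in $F$. Then $F'=F\setminus J$ is closed under factors. Repeating the algorithm for $\val_{F'}$ $O(\lambda)$ times reduces its error to $n^{-10}$ at a cost of $O(\sqrt{|I|}\,\lambda^{4i-3})$ queries. We call it only $\wt O(n)$ times, so we may treat it as exact, also when it is called in superposition.

Let $\head(I)$ be the product of the shortest nonempty prefix of $I$ whose product is not in $F'$. If there is no such prefix, let $\head(I)=z_I$. Define $\tail(I)$ symmetrically by suffixes. As $F'$ is closed under factors, binary search with $\val_{F'}$ finds this prefix. Removing its last letter leaves either the empty word or a word whose product is returned by $\val_{F'}$. Thus, $\head(I)$ and $\tail(I)$, with the corresponding positions, can be computed with $O(\sqrt{|I|}\,\lambda^{4i-2})$ queries.

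We first decide whether $z_I\in F$. Halving $I$ repeatedly gives a balanced binary tree of intervals. Call a leaf \emph{bad} if its letter is not in $F$. Call an inner node with children $I_1,I_2$ \emph{bad} if $\tail(I_1)\head(I_2)\notin F$. If some node is bad, then $z_I$ has a factor outside $F$, so $z_I\notin F$.

Conversely, let $z_I\notin F$, and take a shortest subinterval $I_0$ whose product is not in $F$. If $I_0$ is a single position, then it is a bad leaf. Otherwise, let $a$ and $b$ be its first and last letter, and let $w$ be the product of its interior. The elements $w,aw,wb$ belong to $F$, but $awb$ does not. Assume $w\in J$. Then $aw\in J$ by minimality of $J$. By (G1) we get $aw\gL w$, and therefore $awb\gL wb\in F$, a contradiction. Hence $w\in F'$. Consider the smallest node containing $I_0$, with children $I_1,I_2$. Every proper suffix of $I_0\cap I_1$ lies in the interior of $I_0$, so its product is in $F'$. Thus the suffix defining $\tail(I_1)$ contains $I_0\cap I_1$. Likewise, the prefix defining $\head(I_2)$ contains $I_0\cap I_2$. It follows that $awb$ is a factor of $\tail(I_1)\head(I_2)$, and the node is bad.

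At depth $d$ there are at most $2^d$ nodes, each of length $O(|I|/2^d)$. One Grover search for a bad node at this depth costs
\[
O\big(2^{d/2}\cdot\sqrt{|I|/2^d}\,\lambda^{4i-2}\big)=O\big(\sqrt{|I|}\,\lambda^{4i-2}\big)
\]
queries. We repeat it $O(\lambda)$ times for each of the $O(\lambda)$ depths. This decides whether $z_I\in F$ within the claimed bound.

It remains to compute $z_I$ when $z_I\in F$. If $\val_{F'}(I)\neq\bot$, we are done. Otherwise $z_I\in J$. Then $s=\head(I)$ and $t=\tail(I)$ are factors of $z_I$ outside $F'$, so both belong to $J$. By (G1) we have $s\gR z_I\gL t$, and Lemma~\ref{lem:lookup} gives $z_I$ with one more query.
\end{proof}

\section{The three smallest classes}\label{sec:small}

In this section we complete the proof of Theorem~\ref{thm:main}. The remaining protocols are classical. Both bounds are due to Tesson and Th\'erien \cite{TT05}, who describe the first class differently. We give proofs for our definitions, using the notation of Section~\ref{sec:upper} and $k=|M|$.

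\begin{proposition}\label{prop:log}
If $M\in\DS\cap\Sp$, then $O(\log n)$ bits suffice to compute the product.
\end{proposition}
\begin{proof}
We compute $z_I$ by induction on the size of the set $B$ of letters occurring in $I$. The case $B=\emptyset$ is trivial. Starting from the left, cut off shortest pieces which contain all letters of $B$. Stop when $k$ pieces have been found or the rest misses some letter. Each cut is located with $O(\log n)$ bits, by exchanging the next occurrence of every letter. A piece without its last letter misses a letter of $B$, so its product is available by induction. If there are fewer than $k$ pieces, then induction also applies to the rest, and we are done.

Otherwise, let $p_i$ be the product of the first $i$ pieces, for $0\leq i\leq k$. There are at most $k$ different $\mathcal R$-classes, so $p_i\gR p_{i+1}$ for some $i<k$. By (G3), we have $p_i=p_ie$ for an idempotent $e$ which is $\mathcal J$-below all letters of $B$. Let $m$ be any product of letters in $B$. Since $M\in\DS$, we obtain $em\gJ e$, hence $em\gR e$ and $p_im\gR p_i$. In particular, $z_I\gR p_k$.

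The same procedure from the right either computes $z_I$ or gives an element $t\gL z_I$. Now apply Lemma~\ref{lem:lookup} with $s=p_k$. The total number of recursive calls is bounded in terms of $k$.
\end{proof}

\begin{proposition}\label{prop:loglog}
If $M\in\bfW$, then $O(\log\log n)$ bits and public coins suffice to compute the product.
\end{proposition}
\begin{proof}
Let $w\in M$ be a letter, and let $p,q\in M^*$ be words which contain it $k$ times each. The $\mathcal R$-class of the prefixes of $p$ changes at most $k-1$ times. Hence, by (G3), we can write $p=p_1p_2$ with $[p_1]=[p_1]e$ for an idempotent $e\leJ w$. Dually, $q=q_1q_2$ with $[q_2]=e'[q_2]$ for an idempotent $e'\leJ w$. By the definition of $\bfW$, an occurrence of $w$ between $p_1$ and $q_2$ can be moved directly behind $p_1$ without changing the product. It follows that
\begin{equation}\label{eq:move}
[p\,uwv\,q]=[p\,wuv\,q]\qquad\text{for all }u,v\in M^*.
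\end{equation}

Each player marks the first $k$ and the last $k$ occurrences of every letter in his or her own input. In $x\bowtie y$, an unmarked letter $w$ has at least $k$ occurrences of $w$ on either side. By \eqref{eq:move}, it can be moved directly behind the $k$-th occurrence of $w$, which is marked. Therefore the product is determined by the subword of marked letters and by the elements $w^{N_w}\in M$, where $N_w$ is the number of unmarked occurrences of $w$.

The players exchange their own marked subwords and their contributions to each $w^{N_w}$. This costs $O(1)$ bits. They merge the two subwords by a constant number of comparisons between positions. By (C2), each comparison costs $O(\log\log n)$ bits.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The inclusion $\Com\subseteq\bfW$ is clear. Proposition~\ref{prop:loglog} and the first two items of Proposition~\ref{prop:lower} give $\bfW\subseteq\DS\cap\Sp$. If $M$ is commutative, Bob sends the product of his letters. For any $M$, he can send his whole input. The other upper bounds for $Q_M$ are Propositions~\ref{prop:upper}, \ref{prop:log} and~\ref{prop:loglog}, and the lower bounds are in Proposition~\ref{prop:lower}. Lemma~\ref{lem:synt} transfers them to $Q_L$.
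\end{proof}

By Proposition~\ref{prop:lower}, randomized protocols need $\Theta(n)$ bits in the last two cases of Theorem~\ref{thm:main}. Thus, quantum communication gives an asymptotic advantage exactly for $\Sp\setminus\DS$. A comparison with \cite{TT05} shows that $\DS\cap\Sp$ is the variety $\mathbf{DO}\cap\overline{\mathbf{Ab}}$ which appears there.

\section{A group for every homomorphism}\label{sec:group}

In this section we replace the definition of splitting, which refers to all input lengths, by a single embedding. Let $\gamma:P\to G$ be a homomorphism from a submonoid of $A^*$ to a finite Abelian group, and let $FG(A)$ be the free group over $A$. We define $U(\gamma)$ to be the quotient of $FG(A)\times G$ by the relations
\begin{align}
w&=\gamma(w)&&\text{for }w\in P,\tag{U1}\\
pap^{-1}&=p'ap'^{-1}&&\text{for }a\in A\text{ and }p,q,p',q'\in A^*\text{ with }paq,\ p'aq'\in P.\tag{U2}
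\end{align}

\begin{theorem}\label{thm:group}
The homomorphism $\gamma$ splits if and only if the canonical map $G\to U(\gamma)$ is injective. In particular, $Q_M(n)=o(n)$ if and only if for every $s\in M$ the group $H_s$ is Abelian and embeds canonically into $U(\gamma_s)$.
\end{theorem}
\begin{proof}
Letters which occur in no word of $P$ play no role on either side, so we assume there are none. For each $a\in A$ fix words $p_a,q_a$ with $p_aaq_a\in P$.

First, let $G$ be a subgroup of $U=U(\gamma)$. Choosing coset representatives gives a map $\sigma:U\to G$ with $\sigma(uh)=\sigma(u)h$ for $u\in U$ and $h\in G$. Put $\wt a=p_aap_a^{-1}\in U$ and $\wt\eps=1$. By (U2), we have $pa=\wt ap$ in $U$ whenever $pa$ is a prefix of a word in $P$. Thus, while reading a word $x\bowtie y\in P$, we may multiply by Alice's letters $a$ on the right and by Bob's elements $\wt a$ on the left. Together with (U1), this shows
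\[
\gamma(x\bowtie y)=YX,\qquad\text{where }X=x_1\cdots x_n\text{ and }Y=\wt y_n\cdots\wt y_1.
\]
Hence $\sigma(X)=\sigma(Y^{-1})\gamma(x\bowtie y)$. The maps $f(x)=\sigma(X)$ and $g(y)=\sigma(Y^{-1})^{-1}$ split $\gamma$.

Second, assume that $\gamma$ splits. Let $\approx$ be the congruence on the monoid $A^*\times G$ generated by
\begin{align}
(qp,1)&\approx(\eps,\gamma(pq))&&\text{for }pq\in P,\tag{R1}\\
(pq,\gamma(paq)^{-1})&\approx(p'q',\gamma(p'aq')^{-1})&&\text{for }a\in A\text{ and }paq,\ p'aq'\in P.\tag{R2}
\end{align}
By (R1), both $aq_ap_a$ and $q_ap_aa$ are congruent to elements of $G$. So every letter is invertible, and the quotient is a group. It satisfies (U1), by (R1) with $q=\eps$. It also satisfies (U2), because (U1) gives $pq\,\gamma(paq)^{-1}=pa^{-1}p^{-1}$. Therefore it suffices to show that $G$ embeds into this quotient. Let
\[
(u_0,h_0),\ (u_1,h_1),\ \dots,\ (u_k,h_k)\qquad\text{with }u_0=u_k=\eps
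\]
be a sequence where each step applies (R1) or (R2) in some direction. We have to prove $h_0=h_k$.

A \emph{placed word} is a finite set of rational points labeled by letters. It spells a word, read from left to right. For placed words $x,y$ on disjoint sets, $x\bowtie y$ denotes the word spelled by their union. We construct placed words $x_0,\dots,x_k$ and $y_1,\dots,y_k$ such that $x_i$ spells $u_i$, both $x_{i-1}\bowtie y_i$ and $x_i\bowtie y_i$ belong to $P$, and
\begin{equation}\label{eq:step}
\gamma(x_{i-1}\bowtie y_i)\,h_{i-1}=\gamma(x_i\bowtie y_i)\,h_i.
\end{equation}

We start with $x_0=\emptyset$. Suppose $x_{i-1}$ is given, and let the $i$-th step replace $(\ell,h_\ell)$ by $(r,h_r)$. Thus $(u_{i-1},h_{i-1})=(u\ell v,hh_\ell)$ and $(u_i,h_i)=(urv,hh_r)$. Choose disjoint open intervals, from left to right: one around each point of $u$, one interval $D$ containing the points of $\ell$, and one around each point of $v$. The word $x_i$ keeps the points of $u$ and $v$. Around such a point with label $a$, and inside its interval, $y_i$ places $p_a$ on the left and $q_a$ on the right. Inside $D$ we distinguish two cases.
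\begin{itemize}
\item For (R1), $y_i$ places $p$ and $q$ so that the points of $\ell$ lie between them, and $x_i$ places $r$ between them, too. Then $D$ spells $pq\,pq$ for the side $(qp,1)$, and it spells $pq$ for the side $(\eps,\gamma(pq))$.
\item For (R2), with $\ell=pq$ and $r=p'q'$, the word $y_i$ places $a$ between $p$ and $q$. The word $x_i$ places $p'$ before and $q'$ after this point. Then $D$ spells $paq$ and $p'aq'$, respectively.
\end{itemize}
In both cases $D$ spells words $\hat\ell,\hat r\in P$ with $\gamma(\hat\ell)h_\ell=\gamma(\hat r)h_r$. Every other interval spells the same word $p_aaq_a\in P$ in both unions. This proves \eqref{eq:step}.

Only finitely many points have been used, say $n$. Listing them in increasing order turns each placed word into an element of $A_\eps^n$, and this is compatible with $\bowtie$. Let $f,g$ split $\gamma$ for this length. Canceling $g(y_i)$ in \eqref{eq:step} gives $f(x_{i-1})h_{i-1}=f(x_i)h_i$ for all $i$. Since $x_0=x_k=\emptyset$, we conclude $h_0=h_k$.

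The last assertion follows from Theorem~\ref{thm:main}.
\end{proof}

\section{Applications}

We apply the criterion to languages $\gamma^{-1}(1)$ defined over a prefix code. This operation is due to Sch\"utzenberger \cite{Sch74} and is studied for arbitrary groups in \cite{DW16}. The \emph{double} of a word $a_1\cdots a_k$ is the word $a_1a_1\cdots a_ka_k$.

\begin{lemma}\label{lem:code}
Let $K$ be a finite prefix code such that $K^*$ is star-free. Let $\gamma:K^*\to G$ be a homomorphism to a finite Abelian group, and let $L=\gamma^{-1}(1)$. Suppose the double of some $w\in L$ is not a factor of any word in $K^*$. Then $L$ has randomized communication complexity $\Theta(n)$. Moreover, $Q_L(n)=\wt\Theta(\sqrt n)$ if $G$ embeds canonically into $U(\gamma)$, and $Q_L(n)=\Theta(n)$ otherwise.
\end{lemma}
\begin{proof}
For each element of a universe we use $|w|$ rounds. A player plays $w$ if the element is in his or her set, and empty letters otherwise. The resulting word is in $L$ if and only if the sets are disjoint. So (C1) gives the lower bounds of $\Omega(n)$ bits and $\Omega(\sqrt n)$ qubits.

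If $G$ embeds, then $\gamma$ splits by Theorem~\ref{thm:group}. The syntactic monoid of $K^*$ is aperiodic, so the players can test $x\bowtie y\in K^*$ with $\wt O(\sqrt n)$ qubits. If the test succeeds, Bob sends $g(y)$ and Alice obtains $\gamma(x\bowtie y)$.

If $G$ does not embed, then $\gamma$ does not split. Under the promise $x\bowtie y\in K^*$, the value $\gamma(x\bowtie y)$ is determined by at most $|G|$ tests $(x\bowtie y)v\in L$ with fixed words $v\in K^*$. Hence Lemma~\ref{lem:nonsplit} yields $Q_L(n)=\Omega(n)$.
\end{proof}

\begin{example}
Let $K=\{abc,cba\}$, let $G=\langle\zeta\rangle$ be cyclic of order $m\geq2$, and put $\gamma(abc)=1$ and $\gamma(cba)=\zeta$. Then $\gamma^{-1}(1)$ is the language $L_m$ from the introduction. The language $K^*$ is locally testable, hence star-free, and $aabbcc$ is not a factor of its words.

The relations (U2) for $a$ and $c$ follow from (U1). For $b$ they amount to $aba^{-1}=cbc^{-1}$. Substituting $c=b^{-1}a^{-1}$ in $cba=\zeta$ gives $a^{-1}ba=b\zeta$. Hence $aba^{-1}=b\zeta^{-1}$ and $cbc^{-1}=b\zeta$, so $\zeta^2=1$ in $U(\gamma)$. Thus $Q_{L_m}(n)=\Theta(n)$ for $m\geq3$. For $m=2$, the assignment $a\mapsto\mathbf i$, $b\mapsto\mathbf j$, $c\mapsto-\mathbf k$, $\zeta\mapsto-1$ into the quaternion group respects all relations. Thus $Q_{L_2}(n)=\wt\Theta(\sqrt n)$.
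\end{example}

Consider now a finite linear system $\Sigma$ over $\Z/2\Z$ with a nonempty set $V$ of variables. We write its $i$-th equation as a word $w_i\in V^*$, which lists the variables, and a right-hand side $\beta_i\in\{0,1\}$. Let $G=\{1,\zeta\}$ be the group of order two. The \emph{solution group} $\Gamma_\Sigma$ is the quotient of $FG(V)\times G$ by the relations
\[
aa=1\quad(a\in V),\qquad abab=1\quad(a\neq b\text{ occur in the same }w_i),\qquad w_i=\zeta^{\beta_i}.
\]
Cleve, Liu and Slofstra showed that $\zeta\neq1$ in $\Gamma_\Sigma$ if and only if the nonlocal game of $\Sigma$ has a perfect commuting-operator strategy \cite{CLS17}. We use the following theorem of Slofstra \cite[Section~3]{Slo20}: given $\Sigma$, it is undecidable whether $\zeta=1$ in $\Gamma_\Sigma$.

\begin{theorem}\label{thm:undec}
Given a deterministic finite automaton for a language $L$, it is undecidable whether $Q_L(n)=\wt\Theta(\sqrt n)$ or $Q_L(n)=\Theta(n)$. This remains true under the promise that one of the two cases holds and that the randomized communication complexity of $L$ is $\Theta(n)$.
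\end{theorem}
\begin{proof}
Given $\Sigma$, let $S\subseteq V^*$ consist of $\eps$ and the left-hand sides of the relations above. For $w\in S$, let $\rho(w)\in G$ be the corresponding right-hand side, with $\rho(\eps)=1$. If some word receives two different values, then $\zeta=1$ in $\Gamma_\Sigma$. We can detect this case, so we exclude it. Note that the letters of each word in $S$ commute pairwise in $\Gamma_\Sigma$.

Let $d$ be a new letter and $K=Sd$. This is a finite prefix code. Define $\gamma:K^*\to G$ by $\gamma(wd)=\rho(w)$, and let $L=\gamma^{-1}(1)$. An automaton for $L$ can be computed from $\Sigma$. A word $u$ belongs to $K^*$ if and only if $du$ ends with $d$ and has no factor in $d(V^*\setminus S)d$. Hence $K^*$ is star-free. If $w$ is a longest word in $S$, then $wdwd\in L$, and its double contains a factor in $V^*$ which is longer than $w$. So Lemma~\ref{lem:code} applies.

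We claim $U(\gamma)=\Gamma_\Sigma$. The relations (U1) are equivalent to $d=1$ together with the defining relations of $\Gamma_\Sigma$. It remains to see that they imply (U2). This is trivial for the letter $d$. Let $paq\in K^*$ with $a\in V$. Then $p=p_0p_1$, where $p_0\in K^*$ and $p_1a$ is a prefix of a word in $S$. The element $p_0$ is central by (U1), and all letters of $p_1$ commute with $a$. Thus $pap^{-1}=a$, which proves the claim.

Consequently, $Q_L(n)=\Theta(n)$ if $\zeta=1$ in $\Gamma_\Sigma$, and $Q_L(n)=\wt\Theta(\sqrt n)$ otherwise. The result follows from Slofstra's theorem.
\end{proof}

\begin{corollary}
Membership in the variety $\Sp$ is undecidable, even for monoids in which all subgroups have order at most two. The finite monoids outside $\Sp$ form a recursively enumerable set.
\end{corollary}
\begin{proof}
The code $K=Sd$ above has bounded synchronization delay: if $uvw\in K^*$ and $v\in K$, then $uv\in K^*$. For such codes, every subgroup of the syntactic monoid of $\gamma^{-1}(1)$ divides $G$ or divides the direct product of the syntactic monoids of the sets $K\cap\gamma^{-1}(h)$, see \cite{Sch74} and \cite[Section~3]{DW16}. These sets are finite, so their syntactic monoids are aperiodic. The first assertion now follows from Theorem~\ref{thm:main} and the proof of Theorem~\ref{thm:undec}. For the second, test whether all $H_s$ are Abelian, and search for an element $s$ and a length $n$ for which no maps $f,g$ split $\gamma_s$.
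\end{proof}

\section{Summary}

\begin{table}[ht]
\centering\small
\begin{tabular}{|l|c|c|c|c|c|}
\hline
& $\Com$ & $\bfW$ & $\DS\cap\Sp$ & $\Sp$ & all monoids\\\hline
deterministic \cite{TT05} & $O(1)$ & $\Theta(\log n)$ & $\Theta(\log n)$ & $\Theta(n)$ & $\Theta(n)$\\\hline
randomized \cite{TT05} & $O(1)$ & $\Theta(\log\log n)$ & $\Theta(\log n)$ & $\Theta(n)$ & $\Theta(n)$\\\hline
quantum, \textbf{new} & $O(1)$ & $\Theta(\log\log n)$ & $\Theta(\log n)$ & $\wt\Theta(\sqrt n)$ & $\Theta(n)$\\\hline
\end{tabular}
\caption{Communication complexity of a regular language. The relevant column is the leftmost class containing its syntactic monoid.}\label{tab:summary}
\end{table}

Theorem~\ref{thm:main} places every regular language in one of five quantum complexity classes, and Table~\ref{tab:summary} compares them with the classical ones. The boundary between the last two classes is described by the group embeddings of Theorem~\ref{thm:group}, and it is undecidable by Theorem~\ref{thm:undec}. Our bounds match up to constant factors in four of the classes. For $\Sp\setminus\DS$ they differ by a power of $\log n$, and we do not know whether this factor can always be removed.

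\end{document}
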